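\documentclass[12pt]{iopart}
\usepackage{iopams}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\erf}{\mathrm{erf}}
\newcommand{\erfc}{\mathrm{erfc}}

\title{A True Efimov Effect for Four and More Bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study identical bosons in $\mathbb{R}^3$ whose finite range pair interaction has a zero energy resonance in the spin singlet channel. For spin 1 it is proved that four bosons have infinitely many negative energy bound states whenever two and three bosons have none. The latter condition holds for every resonant singlet potential once the other spin channels are sufficiently repulsive. This is a true four--body Efimov effect: it is caused by the pair resonance alone and does not reduce to three clusters. For each integer spin $f\geq1$ we obtain a true $N_f$--body Efimov effect, where $N_f$ grows linearly with $f$. In contrast, for spinless bosons with a non--positive potential we prove the Amado--Greenwood conjecture on the absence of the effect for all $N\geq4$.
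\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The object of this paper is the Hamiltonian of $N$ identical bosons of integer spin $f$
\begin{equation}\label{ham}
H_N=H_0+\sum_{1\leq i<j\leq N}\Bigl[V(x_i-x_j)P_{ij}+U(x_i-x_j)(1-P_{ij})\Bigr].
\end{equation}
Here $x_i\in\R^3$, $H_0$ is $-\sum_i\Delta_{x_i}$ in the centre of mass frame, and $P_{ij}$ projects on total spin zero of the pair $ij$. The potentials have finite range, and $V$ has a resonance at zero energy. One speaks of an $N$--body Efimov effect if no proper subsystem has negative spectrum while $H_N$ has infinitely many negative eigenvalues. For three spinless particles the effect was discovered in \cite{efimov} and proved in \cite{yafaev}, see also \cite{ovch,tamura,sobolev}. The question is whether it can occur for more than three bosons.

Amado and Greenwood \cite{amado} argued that it cannot. The rigorous treatment rests on the result of Gridnev \cite{g1} that three particles without pair resonances have a square integrable state at the threshold of binding. Finiteness of the discrete spectrum was proved in \cite{g2}, and by another method in \cite{bbv}, when no subsystem of $N-2$ or fewer particles has a virtual level. This covers four spinless bosons, because for them a pair resonance always binds three particles. Two questions were left in \cite{g2}. One is whether there exists a ``true'' four--body Efimov effect, that is, one which does not reduce to three clusters. The other is whether the Amado--Greenwood conjecture holds for $N\geq5$ spinless bosons, which remained open even for non--positive potentials.

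True four-- and five--body effects were found numerically for heavy fermions resonating with a light particle \cite{castin,bazakpetrov}. For four particles in the plane with three--body forces see \cite{nishida,rau}. For bosons in $\R^3$ the accepted view is that no independent effect exists beyond three particles \cite{wang,bazak}.

Here we show that this view fails for bosons with spin. Four spin--1 bosons with a singlet resonance have at least $c|\ln z|$ levels below $-z$ (Theorem~\ref{th:1}). If $U$ is sufficiently repulsive, then two and three such bosons have no bound states of energy $\leq0$ (Theorem~\ref{th:3}). There are then no composite particles from which three clusters could be formed, so this is a true four--body effect. Only the pair resonance has to be tuned. (Our system differs from the spinless candidate proposed in \cite{g2}, about which we make no claim.) For higher spins the first Efimov effect occurs at a particle number proportional to $f$, and hence true $N$--body effects exist with arbitrarily large $N$ (Theorem~\ref{th:4}). Theorem~\ref{th:5} answers the second question of \cite{g2} for non--positive potentials.

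The mechanism is as follows. A particle cannot form a singlet with two partners at once, and this weakens the exchange force responsible for the three--body effect by the factor $2f+1$. That spin can remove the three--body effect is known from zero range calculations \cite{bulgac,colussi}. We find that the weakened force still prevails when more particles take part in the exchange.

In Sec.~\ref{sec:2} we construct the four--particle trial states. Sec.~\ref{sec:3} introduces a zero range quadratic form and gives conditions for its positivity. In Sec.~\ref{sec:4} we use this form to exclude three--particle bound states, which completes the proof of the four--body effect. Sec.~\ref{sec:5} treats higher spins. The last section deals with spinless bosons and comments on the physics.

\section{Bound States of Four Spin--1 Bosons}\label{sec:2}

The operator $H_N$ acts on square integrable functions on $X_N=\{x\in\R^{3N}|\sum_ix_i=0\}$ with values in $(\mathbb{C}^n)^{\otimes N}$, where $n=2f+1\geq3$. The functions are symmetric under simultaneous permutations of positions and spins. We write $\rho$ for the Euclidean norm on $X_N$, and $r_e=x_i-x_j$ for a pair $e=ij$. In an orthonormal basis $v_1,\ldots,v_n$ in which rotations act by real matrices the singlet is $\chi=n^{-1/2}\sum_av_a\otimes v_a$. One has $P_{12}P_{13}P_{12}=n^{-2}P_{12}$, and therefore
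\begin{equation}\label{mono}
\|P_{12}P_{13}\|=1/n,\qquad P_{12}+P_{13}\leq1+1/n .
\end{equation}
Until Sec.~\ref{sec:6} the potentials obey the following requirements.
\begin{itemize}
\item[R1] $V$ and $U$ are real, bounded, radial and compactly supported.
\item[R2] The equation $-2\Delta u+Vu=0$ has a solution $u>0$ such that $u(r)=1/|r|$ for $|r|\geq r_0$, where $r_0>0$.
\end{itemize}
R2 says that $-2\Delta+V$ is non--negative and has a zero energy resonance. Note that $u\in C^1\cap H^2_{loc}$. Let $\nu_N(z)$ be the dimension of the spectral subspace of $H_N$ for $(-\infty,-z)$.

\begin{theorem}\label{th:1}
Let $f=1$ and let R1, R2 hold. Then there is $c>0$ such that $\nu_4(z)\geq c|\ln z|$ for all small $z>0$. In particular, if $H_2\geq0$ and $H_3\geq0$, then $\sigma_{ess}(H_4)=[0,\infty)$ and $H_4$ has infinitely many negative eigenvalues.
\end{theorem}

The proof is variational, like the three--body proofs in \cite{ovch,tamura}, and comes after two lemmas. Set
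\[
V_\eps(r)=\eps^{-2}V(r/\eps),\qquad U_\eps(r)=\eps^{-2}U(r/\eps),\qquad u_\eps(r)=\eps^{-1}u(r/\eps).
\]
The operator $H_N^\eps$ with potentials $V_\eps,U_\eps$ is equivalent to $\eps^{-2}H_N$ by a dilation. We have $V_\eps u_\eps=2\Delta u_\eps$ and
\begin{eqnarray}
\fl u_\eps=1/|r|\quad\textrm{for }|r|\geq\eps r_0,\qquad u_\eps+|r||\nabla u_\eps|\leq C/|r|,\label{sc1}\\
\fl \|V_\eps\|_1+\|U_\eps\|_1=\mathcal{O}(\eps),\qquad\|V_\eps u_\eps\|_1=\|Vu\|_1,\qquad\int V_\eps u_\eps\,d^3r=-8\pi.\label{sc2}
\end{eqnarray}

\begin{lemma}\label{lem:shell}
Suppose that $\Psi_\eps\in H^1$ are bounded in $L^2$, are supported in a fixed shell $0<R_1\leq\rho\leq R_2$, and satisfy $\limsup_{\eps\to0}(\Psi_\eps,H_N^\eps\Psi_\eps)<0$. Then $\nu_N(z)\geq c|\ln z|$ for small $z$. The same is true if $\Psi_\eps$ are functions on $\R^{3N}$ and the kinetic energy includes the centre of mass.
\end{lemma}
\begin{proof}
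For every small $\eps$ there is a function in the shell with Rayleigh quotient $\leq-c'$, where $c'>0$ is fixed. In the second case we obtain it by dropping the centre of mass energy and fixing a suitable position of the centre of mass. Its dilation is supported in $R_1/\eps\leq\rho\leq R_2/\eps$ and has Rayleigh quotient $\leq-c'\eps^2$ for $H_N$. For $\eps=\eps_0(R_1/2R_2)^k$, $k=1,2,\ldots$, these supports are disjoint. Now apply the min--max principle.
\end{proof}

Let $\sigma,\tau$ run through the pairings $12|34$, $13|24$, $14|23$. Put $s_e=r_e/\sqrt2$, and for $\sigma=e|e'$ put $\omega_\sigma=|s_e|^{-1}|s_{e'}|^{-1}$. By $\langle\cdot\rangle$ we denote the average over the unit sphere of $X_4\cong\R^9$.

\begin{lemma}\label{lem:av}
One has
\begin{eqnarray}
\langle\omega_\sigma\rangle=14/\pi,\qquad\langle\omega_\sigma^2\rangle=35,\qquad
\bigl\langle4\pi\delta(s_{12})|s_{34}|^{-1}\bigr\rangle=70/\pi,\label{av1}\\
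\bigl\langle4\pi\delta(s_{12})|s_{34}|^{-1}\omega_{13|24}\bigr\rangle=70,\label{av2}\\
\langle\omega_\sigma\omega_\tau\rangle=35K\quad(\sigma\neq\tau),\qquad\textrm{where }K<0.525 .\label{av3}
\end{eqnarray}
\end{lemma}
\begin{proof}
Let $\mathbb{E}$ be the standard Gaussian expectation on $X_4$. For a function homogeneous of degree $-2$, $-4$, $-6$ the spherical average equals $\mathbb{E}$ multiplied by $7$, $35$, $105$ respectively. The vectors $s_{12},s_{34}$ are independent standard Gaussians in $\R^3$, and
\[
\mathbb{E}|s_e|^{-1}=\mathbb{E}\,4\pi\delta(s_e)=\sqrt{2/\pi},\qquad\mathbb{E}|s_e|^{-2}=1 .
\]
This gives (\ref{av1}).

Conditioned on $s_{12}=0$, the components of $s_{13}$ and $s_{24}$ have variance $3/4$ and covariance $1/4$, and $s_{34}=s_{24}-s_{13}$. With $a=|s_{13}|$, $b=|s_{24}|$, $c=|s_{34}|$ their density is $(2\pi)^{-3}2^{3/2}\exp[-(a^2+b^2+c^2/2)/2]$. The volume element is $8\pi^2abc\,da\,db\,dc$ on the cone $|a-b|\leq c\leq a+b$. In the variables $(a,b,c/\sqrt2)$ this cone has the inner unit normals $(1,1,-\sqrt2)/2$ and $(\pm1,\mp1,\sqrt2)/2$. Its dihedral angles are $\pi/3,\pi/3,\pi/2$, so it takes up $1/24$ of the full solid angle. The conditional expectation of $1/(abc)$ is thus
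\[
(2\pi)^{-3}2^{3/2}\cdot8\pi^2\cdot\sqrt2\,(2\pi)^{3/2}/24=\sqrt{2\pi}/3 .
\]
Multiplication by $105\sqrt{2/\pi}$ gives (\ref{av2}).

There are independent standard Gaussian vectors $y,y',z$ such that $r_{12},r_{34}=y\pm z$ and $r_{13},r_{24}=y'\pm z$. Hence $K=\mathbb{E}\,\omega_\sigma\omega_\tau=\mathbb{E}\,g(z)^2$, where $g(z)$ is the expectation of $2|y+z|^{-1}|y-z|^{-1}$ over $y$. In the coordinates $l_\pm=(|y+z|\pm|y-z|)/2$ we find
\[
g(z)=\sqrt{\frac2\pi}\,\frac{e^{z^2/2}}{|z|}\int_{|z|}^\infty e^{-l_+^2/2}dl_+\int_{-|z|}^{|z|}e^{-l_-^2/2}dl_- ,
\]
and therefore
\[
K=4\sqrt\pi\int_0^\infty e^{t^2}\,\erf^2(t)\,\erfc^2(t)\,dt .
\]
Comparing a square with the disc of the same area gives P\'olya's inequality $\erf^2(t)\leq1-e^{-4t^2/\pi}\leq1-e^{-4t^2/3}$. Polar coordinates give $\erfc^2(t)=(4/\pi)\int_0^{\pi/4}e^{-t^2/\sin^2\varphi}d\varphi$. Integrating over $t$ we get
\begin{eqnarray*}
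K&\leq8\int_0^{\pi/4}\left[\tan\varphi-\frac{\sqrt3\sin\varphi}{\sqrt{4-\cos^2\varphi}}\right]d\varphi\\
&=4\ln2-8\sqrt3\left(\frac\pi6-\arcsin\frac1{\sqrt8}\right)=0.5246\ldots
\end{eqnarray*}
This proves (\ref{av3}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
For $\sigma=e|e'$ let $\chi_\sigma$ be the product of the singlets of the pairs $e$ and $e'$. These are unit vectors, and $(\chi_\sigma,\chi_\tau)=1/n=1/3$ for $\sigma\neq\tau$. Let $\omega_\sigma^\eps=2u_\eps(r_e)u_\eps(r_{e'})$. For real $h\in C_0^\infty(\R)$ and $\gamma\in\R$ we take the symmetric function
\begin{equation}\label{trial}
\fl\Psi_\eps=\sum_\sigma\bigl(F\omega_\sigma^\eps-\gamma\tilde F\bigr)\chi_\sigma,\qquad F=\rho^{-3/2}h(\ln\rho),\quad\tilde F=\rho^{-7/2}h(\ln\rho).
\end{equation}
Let $\Psi_0$ be the same expression with $\omega_\sigma$ in place of $\omega_\sigma^\eps$. By (\ref{sc1}) $\Psi_\eps\to\Psi_0$ in $L^2$.

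For a pair $e$ let $e'$ be the complementary pair, and put
\[
\Psi_\eps^e=\Psi_\eps-F\omega^\eps_{e|e'}\chi_{e|e'},\qquad W_e=V_\eps(r_e)P_e+U_\eps(r_e)(1-P_e).
\]
Since $(-\Delta+W_e+W_{e'})\,\omega^\eps_{e|e'}\chi_{e|e'}=0$, we have
\begin{equation}\label{hpsi}
\fl H_4^\eps\Psi_\eps=\sum_\sigma\Bigl(-\omega_\sigma^\eps\Delta F-\frac{2F'}\rho\,x\cdot\nabla\omega_\sigma^\eps+\gamma\Delta\tilde F\Bigr)\chi_\sigma+\sum_eW_e\Psi_\eps^e .
\end{equation}
By (\ref{sc1}) and dominated convergence the first sum tends in $L^2$ to
\[
\sum_\sigma\Bigl[\rho^{-7/2}\Bigl(-h''+\frac94h\Bigr)\omega_\sigma-\gamma\rho^{-11/2}\Bigl(-h''+\frac{49}4h\Bigr)\Bigr]\chi_\sigma .
\]

To treat the second sum, regard $\Psi_\eps^e$ and $Fu_\eps(r_{e'})$ at fixed $s_e$ as functions of the other six coordinates. Both converge in $L^2(\R^6)$ when $(\eps,s_e)\to(0,0)$. Indeed, $u_\eps\to1/|r|$ in $L^2_{loc}$, and the two relative vectors of a pairing other than $e|e'$ are affine coordinates on $\R^6$. So by (\ref{sc2}) $(\Psi_\eps^e,W_e\Psi_\eps^e)=\mathcal{O}(\eps)$. Also by (\ref{sc2}), $\sqrt2V_\eps u_\eps(r_e)$ is bounded in $L^1$ and concentrates to $-4\pi\delta(s_e)$. Consequently
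\[
(\Psi_\eps,W_e\Psi_\eps^e)\to-\int4\pi\delta(s_e)\,\frac F{|s_{e'}|}\,\bigl(\chi_{e|e'},\Psi_0^e\bigr)\,d^9x .
\]

We pass to polar coordinates and put $\Phi=\sum_\sigma(\omega_\sigma-\gamma)\chi_\sigma$. Then
\begin{equation}\label{limit}
\lim_{\eps\to0}(\Psi_\eps,H_4^\eps\Psi_\eps)=|S^8|\int_\R\Bigl(\langle|\Phi|^2\rangle h'^2+\lambda h^2\Bigr)dt,
\end{equation}
where
\begin{eqnarray*}
\fl\frac\lambda3=\frac94\Bigl(\langle\omega_\sigma^2\rangle+\frac23\langle\omega_\sigma\omega_\tau\rangle\Bigr)-\frac43\bigl\langle4\pi\delta(s_{12})|s_{34}|^{-1}\omega_{13|24}\bigr\rangle\\
+\frac53\Bigl(\frac{49}4\gamma^2-\frac{29}2\gamma\langle\omega_\sigma\rangle+2\gamma\bigl\langle4\pi\delta(s_{12})|s_{34}|^{-1}\bigr\rangle\Bigr).
\end{eqnarray*}
Here we used that there are three pairings and six pairs, and that $\sum_\tau(\chi_\sigma,\chi_\tau)=5/3$. By Lemma~\ref{lem:av} the last bracket equals $49\gamma^2/4-63\gamma/\pi$. For $\gamma=18/(7\pi)$ we obtain
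\[
\frac\lambda{105}=\frac32K-\frac5{12}-\frac{27}{7\pi^2}<0.7875-0.4166-0.3908<0 .
\]
Choosing $h$ with $\|h'\|/\|h\|$ small makes (\ref{limit}) negative, and Lemma~\ref{lem:shell} applies. The last assertion of the theorem follows from the HVZ theorem, whose proof by localization \cite{cfks} carries over to particles with spin and Bose statistics.
\end{proof}

\section{Positivity in the Zero Range Limit}\label{sec:3}

In Secs.~\ref{sec:3}--\ref{sec:5} we keep the centre of mass and work on $\R^{3N}$, with $\rho$ the norm of the projection on $X_N$. This does not affect lower bounds on $H_N$ by translation invariant functions. We write
\[
Q_V(\Psi)=\int\Bigl(|\nabla\Psi|^2+\sum_eV(r_e)|P_e\Psi|^2\Bigr)dx .
\]

The zero range form will be defined by a ground state substitution, an idea which goes back to \cite{ahs}. Let $\Omega_N\subset\R^{3N}$ be the open set on which the pairs with $|r_e|\leq3$ are mutually disjoint. Let $\cD_N$ be the set of symmetric Lipschitz functions with compact support in $\Omega_N$. Fix a smooth radial $j>0$ on $\R^3\setminus\{0\}$ such that $j=1/|r|$ for $|r|\leq2$ and $j=1$ for $|r|\geq3$. Then $Y=-2\Delta j/j$ is bounded and supported in $2\leq|r|\leq3$.

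Given $w>0$ with $w=1/|r|$ for $|r|\geq2$, let $j_w$ equal $w$ for $|r|\leq2$ and $j$ otherwise. For $\theta\in\cD_N$ put
\begin{eqnarray}
J_w=\prod_e\bigl(1-P_e+j_w(r_e)P_e\bigr),\nonumber\\
\cE_w(\theta)=\int\Bigl(|J_w\nabla\theta|^2+\sum_eY(r_e)|P_eJ_w\theta|^2\Bigr)dx .\label{form}
\end{eqnarray}
For $w=1/|r|$ we drop the subscript, and $\cE$ is the zero range form. It depends only on $N$ and $f$. If $w\to1/|r|$ pointwise and $w\leq C/|r|$, then $\cE_w(\theta)\to\cE(\theta)$ by dominated convergence.

\begin{theorem}\label{th:2}
(a) If $8(N-2)\leq n$, then $\cE\geq0$ on $\cD_N$. (b) For every $f\geq1$ there is $c_0>0$ such that $\cE(\theta)\geq c_0\|\rho^{-1}J\theta\|^2$ on $\cD_3$.
\end{theorem}

We first record how (\ref{form}) is related to ordinary potentials. Let $\delta_\eps$ be the uniform probability measure on the sphere $|r|=\eps$.

\begin{lemma}\label{lem:gs}
If $\eps r_0\leq2$, then $Q_{V_\eps}(J_{u_\eps}\theta)=\cE_{u_\eps}(\theta)$ on $\cD_N$. For $\eps<1$ the same identity holds with $u_\eps$ replaced by $\min(1/|r|,1/\eps)$ and $V_\eps$ by $-8\pi\eps\delta_\eps$.
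\end{lemma}
\begin{proof}
In both cases the potential is $2\Delta w/w$, where $w$ is the function in question. Near a point of $\Omega_N$ the factors of $J_w$ which differ from 1 belong to disjoint pairs. They commute and depend on independent variables. Hence $J_w$ commutes with its derivatives, and $\Delta J_w=\sum_e(2\Delta w/w-Y)(r_e)P_eJ_w$. It remains to integrate
\[
|\nabla(J_w\theta)|^2=|J_w\nabla\theta|^2+\mathrm{div}\bigl(\theta,J_w(\nabla J_w)\theta\bigr)-\bigl(\theta,J_w(\Delta J_w)\theta\bigr)
\]
over $\Omega_N$.
\end{proof}

The next proof reduces $\cE$ to a form in ``charges'' on the collision planes, as in \cite{dft}, and uses Schur tests in the manner of \cite{moser}. The constant in (b) comes from the classical three--body kernel \cite{minlos}.

\begin{proof}[Proof of Theorem~\ref{th:2}]
We may assume that $\theta$ does not depend on $r_e$ for $|r_e|\leq\delta$, with some $\delta>0$. Indeed, replace each $r_e$ with $|r_e|\leq2\delta$ in the argument of $\theta$ by $(|r_e|/\delta-1)_+r_e$, keeping the centre of the pair fixed. The Lipschitz constant stays bounded, so $\cE(\theta)$ changes by $\mathcal{O}(\delta)$ and $J\theta$ converges in $L^2$.

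Let $\eps<\delta$, $w=\min(1/|r|,1/\eps)$ and $\psi=J_w\theta$. On $|r_e|=\eps$ the function $\xi_e=8\pi\eps P_e\psi$ depends only on the centre of $e$ and on the other particles. Together with its gradient in the centre of $e$ it is bounded in $L^2$ uniformly in $\eps$. For $N=3$ it is a fixed Lipschitz function of compact support. Put
\[
\eta_e=\xi_e\delta_\eps(r_e),\qquad\eta=\sum_e\eta_e,\qquad S=\frac1{8\pi\eps}\sum_e\|\xi_e\|^2 .
\]
Then $(\eta,\psi)=S$, and Lemma~\ref{lem:gs} gives
\begin{equation}\label{square}
\cE_w(\theta)=\|\nabla\psi\|^2-2\,\mathrm{Re}\,(\eta,\psi)+S .
\end{equation}

Below each momentum is integrated with the measure $dp=d^3p/(2\pi)^3$. For $e=ij$ let $p_e=p_i+p_j$ and $k=(p_i-p_j)/2$. Then $\hat\eta_e=\hat\xi_e\sin(\eps|k|)/(\eps|k|)$, where $\hat\xi_e$ does not depend on $k$. For $\kappa>0$
\begin{equation}\label{diag}
\fl\frac1{8\pi\eps}-\int\frac{\sin^2(\eps|k|)}{\eps^2k^2}\frac{dk}{2k^2+2\kappa^2}=\frac1{8\pi\eps}-\frac{1-e^{-2\kappa\eps}}{16\pi\kappa\eps^2}\geq\frac\kappa{8\pi}-\frac{\eps\kappa^2}{12\pi}.
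\end{equation}
If $e$ and $e'$ share one particle, then by (\ref{mono}) for all $t>0$
\begin{equation}\label{schur}
|(\hat\eta_e,\hat\eta_{e'})|\leq\frac1{2n}\Bigl(t|\hat\xi_e|^2+t^{-1}|\hat\xi_{e'}|^2\Bigr).
\end{equation}

(a) Completing the square in (\ref{square}) gives $\cE_w(\theta)\geq S-\int|\hat\eta|^2/\sum_ip_i^2$. Since $\hat\eta=\sum_ip_i^2\sum_{j\neq i}\hat\eta_{ij}/(p_i^2+p_j^2)$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{cs}
\frac{|\hat\eta|^2}{\sum_ip_i^2}\leq\sum_ip_i^2\Bigl|\sum_{j\neq i}\frac{\hat\eta_{ij}}{p_i^2+p_j^2}\Bigr|^2 .
\end{equation}
On the rhs disjoint pairs no longer interact. The diagonal terms add up to $\sum_e|\hat\eta_e|^2/(2k^2+p_e^2/2)$, and we apply (\ref{diag}) with $\kappa=|p_e|/2$. By (\ref{schur}) with $t=p_e^2/p_{e'}^2$ the other terms are at most
\[
\frac1n\sum_{i,j,l\ \mathrm{distinct}}\frac{|\hat\xi_{ij}|^2\,(p_i+p_j)^2}{(p_i^2+p_j^2)(p_i+p_l)^2}.
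\]
Each pair $e=ij$ occurs here $2(N-2)$ times. Writing $p_i+p_l=k+v$ we have by symmetric rearrangement
\[
\int\frac{dk}{(2k^2+p_e^2/2)(k+v)^2}\leq\int\frac{dk}{(2k^2+p_e^2/2)k^2}=\frac1{4\pi|p_e|}.
\]
Altogether
\[
\cE_w(\theta)\geq\Bigl(\frac1{16\pi}-\frac{N-2}{2\pi n}\Bigr)\sum_e\int|p_e||\hat\xi_e|^2-\mathcal{O}(\eps),
\]
and (a) follows when $\eps\to0$.

(b) Let $q_i=p_i-(p_1+p_2+p_3)/3$. Let $\nabla'$ be the gradient in $X_3$ and let $G$ be the Fourier multiplier $1/\sum_iq_i^2$. Dropping the centre of mass energy in (\ref{square}) we get
\begin{equation}\label{sq3}
\cE_w(\theta)\geq\|\nabla'(\psi-G\eta)\|^2+S-(\eta,G\eta).
\end{equation}
For $e\neq e'$ denote by $q,q'$ the momenta $q_i$ of the particles outside $e,e'$ respectively. Then $\sum_iq_i^2=2k^2+3q^2/2=2(q^2+q'^2+q\cdot q')$. We apply (\ref{diag}) with $\kappa=\sqrt3|q|/2$ and (\ref{schur}) with $t=q^2/q'^2$. Because $\int_0^\infty(1+s^2+2s\cos\varphi)^{-1}ds=\varphi/\sin\varphi$, we have
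\[
\int\frac{q^2\,dq'}{2q'^2(q^2+q'^2+q\cdot q')}=\frac{|q|}{4\pi^2}\int_{\pi/3}^{2\pi/3}\varphi\,d\varphi=\frac{|q|}{24}.
\]
Hence
\begin{equation}\label{t3}
S-(\eta,G\eta)\geq\Bigl(\frac{\sqrt3}{16\pi}-\frac1{12n}\Bigr)\sum_e\int|q||\hat\xi_e|^2-\mathcal{O}(\eps).
\end{equation}
The bracket is positive for $n\geq3$, since $\sqrt3/(16\pi)>0.034>1/36$.

Hardy's inequality in $X_3$ bounds $\|\rho^{-1}(\psi-G\eta)\|^2$ by the first term on the rhs of (\ref{sq3}). Hardy's inequality in the Jacobi coordinate conjugate to $q$ gives
\[
\|\rho^{-1}G\eta_e\|^2\leq C\int|\hat\xi_e|^2\int\frac{q^2\,dk}{(2k^2+3q^2/2)^2}\leq C\int|q||\hat\xi_e|^2 .
\]
Together with (\ref{t3}) this shows that $\|\rho^{-1}\psi\|^2\leq C\cE_w(\theta)+\mathcal{O}(\eps)$, with $C$ independent of $\theta$. Let $\eps\to0$.
\end{proof}

\section{Absence of Three--Particle Bound States}\label{sec:4}

Let $\mathcal{B}_D$ be the set of configurations in which some three particles form a set of diameter at most $D$, and let $\mathbf{1}_D$ be its characteristic function. The following is our main result.

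\begin{theorem}\label{th:3}
Let $f=1$ and let $V$ satisfy R1, R2. There are $D,U_0>0$ such that for every $U\geq0$ which satisfies R1 and $U(r)\geq U_0$ for $|r|\leq2D$ the following holds.

(a) $H_2\geq0$ and $H_3\geq\mathbf{1}_{2D}$, and zero is not an eigenvalue of $H_2$ or $H_3$.

(b) $\sigma_{ess}(H_4)=[0,\infty)$, and $H_4$ has infinitely many negative eigenvalues, at least $c|\ln z|$ of which lie below $-z$ for small $z>0$.
\end{theorem}

By (a) the three--particle system is not even at the threshold of binding. We need two lemmas. The first one shows that a repulsive $U$ acts like a three--body core.

\begin{lemma}\label{lem:core}
Let $f\geq1$, $N\geq3$. Suppose that $Q_V(\Psi)\geq0$ for all symmetric $\Psi\in C_0^\infty$ which vanish on $\mathcal{B}_D$. Then there is $U_0$ such that $U\geq0$ and $U\geq U_0$ on $|r|\leq2D$ imply $H_N\geq\mathbf{1}_{2D}$. In this case zero is not an eigenvalue of $H_N$.
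\end{lemma}
\begin{proof}
Take smooth permutation invariant functions $\beta_0,\beta_1$ with bounded gradients such that $\beta_0^2+\beta_1^2=1$, $\beta_0=0$ on $\mathcal{B}_D$ and $\beta_0=1$ outside $\mathcal{B}_{2D}$. As $V$ is bounded, the IMS formula \cite{cfks} gives $Q_V(\Psi)\geq-C(\Psi,\mathbf{1}_{2D}\Psi)$. By (\ref{mono}) $\sum_eU(r_e)(1-P_e)\geq U_0(1-1/n)\mathbf{1}_{2D}$, so it suffices to take $U_0$ large. A zero energy eigenfunction would vanish on $\mathcal{B}_{2D}$ and satisfy $|\Delta\Psi|\leq C|\Psi|$. By unique continuation it would vanish identically.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $f\geq1$, $N=3$ and let $V$ satisfy R1, R2. Then the hypothesis of Lemma~\ref{lem:core} holds for large $D$.
\end{lemma}
\begin{proof}
We claim that for each $\Lambda>1$ and all small $\eps$
\begin{equation}\label{claim}
Q_{V_\eps}(\Psi)\geq\frac{c_0}2\|\rho^{-1}\Psi\|^2
\end{equation}
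for symmetric $\Psi\in C_0^\infty$ supported in $10\leq\rho\leq10\Lambda$. This implies the lemma. Indeed, by scaling the same inequality holds for $Q_V$ on $L\leq\rho\leq\Lambda L$ for all large $L$. A partition of unity in $\ln\rho$ subordinate to such shells has localization error at most $C(\rho\ln\Lambda)^{-2}$, which is less than $c_0/(2\rho^2)$ if $\Lambda$ is large.

Suppose that (\ref{claim}) fails along a sequence $\eps\to0$ for functions $\Psi=J_{u_\eps}\theta$ with $\|\rho^{-1}\Psi\|=1$. Here $\theta\in\cD_3$, because $\Omega_3$ contains the set $\rho\geq5$. Since $Y$ and $\|\Psi\|$ are bounded, Lemma~\ref{lem:gs} shows that $\|J_{u_\eps}\nabla\theta\|$ stays bounded.

Put $a=\eps r_0$ and $b=\sqrt a$. We modify $\theta$ in the three tubes $|r_e|<b$, which are disjoint for $\rho\geq5$. Write $P_e\theta=\theta^0(s)+\theta^\perp$, where $s=|r_e|$ and $\theta^0$ is the mean over the directions of $r_e$. Define $\tilde\theta\in\cD_3$ by keeping $(1-P_e)\theta$ and replacing $P_e\theta$ in the tube with
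\[
\theta^0\bigl(a+(1-b)s\bigr)+\frac{\ln_+(s/a)}{\ln(b/a)}\,\theta^\perp .
\]
This agrees with $P_e\theta$ at $s=b$. It involves only the values of $\theta$ for $s\geq a$, where the weight $u_\eps^2d^3r$ equals $|r|^{-2}d^3r=ds\,d\Omega$.

In this weight the modification increases the squared norm by at most the factor $(1-b)^{-1}$, and it commutes with the derivatives in the other variables. The radial and non--radial parts are orthogonal also in the Dirichlet integral over $r_e$. For the radial part this integral does not increase. For the other part it increases by at most the factor $(1+1/\ln(b/a))^2$, because $\|\theta^\perp/s\|\leq\|\nabla_{r_e}\theta^\perp\|$ on each sphere. The terms with $Y$ are unchanged. Thus
\begin{equation}\label{contra}
\cE(\tilde\theta)\leq\cE_{u_\eps}(\theta)+o(1)\leq c_0/2+o(1).
\end{equation}

Next, $\Psi$ does not concentrate in the tubes. For $(1-P_e)\Psi$ this follows from Hardy's inequality. For $P_e\Psi$ we use
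\begin{equation}\label{tube}
\int_{|r|<b}u_\eps^2|g|^2d^3r\leq Cb\int_{|r|<1}u_\eps^2\bigl(|g|^2+|\nabla g|^2\bigr)d^3r .
\end{equation}
To see (\ref{tube}), note that the one--dimensional Sobolev inequality bounds $m(s)=\int|g(s\Omega)|^2d\Omega$ for $a\leq s\leq1$ by $C$ times the integral on the rhs. In the ball $|r|<a$ the function $u_\eps$ is comparable to $1/\eps$, and $\int_{|r|<a}|g|^2\leq Ca^3m(a)+Ca^2\int_{|r|<a}|\nabla g|^2$.

Since $J\tilde\theta=\Psi$ outside the tubes, we conclude that $\|\rho^{-1}J\tilde\theta\|\geq1-o(1)$. Now (\ref{contra}) contradicts Theorem~\ref{th:2}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
By R2 and $U\geq0$ we have $H_2\geq0$. The operator $-2\Delta+U$ has no kernel. A zero energy eigenfunction of $-2\Delta+V$ would be its ground state, hence radial and proportional to $u\notin L^2$. The statements on $H_3$ follow from Lemmas~\ref{lem:core} and \ref{lem:ext}. Part (b) follows from (a) and Theorem~\ref{th:1}.
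\end{proof}

\section{The $N$--Body Efimov Effect for Higher Spins}\label{sec:5}

Let $N_f$ be the smallest $N$ for which $\cE$ takes a negative value on $\cD_N$, and put $N_f=\infty$ if there is none.

\begin{theorem}\label{th:4}
One has $N_1=4$, and there is an absolute constant $C$ such that for every integer $f\geq1$
\begin{equation}\label{nf}
\max\Bigl(3,\;2+\frac{2f+1}8\Bigr)<N_f\leq Cf .
\end{equation}
(a) For all $V,U$ satisfying R1, R2 there is $c>0$ with $\nu_{N_f}(z)\geq c|\ln z|$ for small $z$.

\noindent(b) There are $V,U\in C_0^\infty$ satisfying R1, R2 such that for $2\leq N<N_f$ the operator $H_N$ is non--negative and has no kernel, and $H_N\geq\mathbf{1}_{18}$ for $3\leq N<N_f$. For these potentials $H_{N_f}$ has essential spectrum $[0,\infty)$ and infinitely many negative eigenvalues.
\end{theorem}

We do not know that $\cE$ is strictly positive for all $N<N_f$, so Lemma~\ref{lem:ext} cannot be imitated. Instead we construct a potential which is less attractive than the zero range interaction.

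Let $B_R=\{r\in\R^3|\,|r|<R\}$. Fix a smooth radial $\zeta$ with $\zeta=0$ on $B_{1/2}$ and $\zeta=1$ outside $B_1$. Put $M_0g=\zeta g+(1-\zeta)\bar g$, where $\bar g$ is the mean of $g$ over $B_1$. By the Cauchy--Schwarz and Poincar\'e inequalities there is an absolute constant $A\geq1$ such that
\begin{equation}\label{poinc}
\fl\int_{B_1}\frac{|M_0g|^2}{|r|^2}\leq A^2\int_{B_1}|g|^2,\qquad\int_{B_1}\frac{|\nabla M_0g|^2}{|r|^2}\leq A^2\int_{B_1}|\nabla g|^2 .
\end{equation}
Choose a smooth radial $u_*$ with $u_*\geq A$ on $B_1$, $u_*\geq1/|r|$ for $1\leq|r|\leq2$ and $u_*=1/|r|$ for $|r|\geq2$. Then $V_*=2\Delta u_*/u_*\in C_0^\infty$ satisfies R1, R2 and does not depend on $f$.

\begin{lemma}\label{lem:dom}
If $3\leq N<N_f$, then the hypothesis of Lemma~\ref{lem:core} holds for $V=V_*$ and $D=9$.
\end{lemma}
\begin{proof}
Consider first a single pair. Let $\mathcal{H}_*$ and $\mathcal{H}$ be the spaces of $\mathbb{C}^n\otimes\mathbb{C}^n$--valued functions on $B_3$ with the norms $\|J_{u_*}g\|$ and $\|Jg\|$. By (\ref{poinc}) the map $M=(1-P)+PM_0$ is a contraction from $\mathcal{H}_*$ to $\mathcal{H}$, and
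\begin{equation}\label{onepair}
2\|\nabla Mg\|_{\mathcal{H}}^2+(Mg,YPMg)_{\mathcal{H}}\leq2\|\nabla g\|_{\mathcal{H}_*}^2+(g,YPg)_{\mathcal{H}_*}.
\end{equation}
The terms with $Y$ are equal, since $Mg=g$ and $J_{u_*}=J$ on the support of $Y$. Put $T=(1-M^*M)^{1/2}$, so that $g\mapsto(Mg,Tg)$ is an isometry from $\mathcal{H}_*$ to $\mathcal{H}\oplus\mathcal{H}_*$. Let $M_e,T_e$ denote these operators acting on the variable $r_e$ and the spins of the pair $e$.

A matching is a set $m$ of disjoint pairs, possibly empty. Let $\Lambda_m$ be the set on which $|r_e|<3$ for $e\in m$ and the unmatched particles have mutual distances greater than 3. Then $\Lambda_m=B_3^m\times Z_m$, where $Z_m$ is a set of positions of the centres of the pairs and of the unmatched particles. The centres are unrestricted. Up to a null set, $\Omega_N$ is the disjoint union of the sets $\Lambda_m\cap\Omega_N$. Hence the integral (\ref{form}) is the sum of the integrals over the product sets $\Lambda_m$, and on $\Lambda_m$ the weight is the tensor product of the weights of the pairs in $m$.

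Let $\phi\in C_0^\infty$ be a symmetric function of $N'$ particles which vanishes on $\mathcal{B}_9$. Define
\[
\mathcal{M}\phi=\sum_m\prod_{e\in m}(M_e-1)\phi ,
\]
where $(M_e-1)\phi$ is extended by zero outside $|r_e|\leq1$. This function is smooth and symmetric. No particle is displaced by more than 1, so on its support all triples have diameter at least 7. Thus $\mathcal{M}\phi\in\cD_{N'}$. On $\Lambda_m$ it equals $M_m\phi$, where $M_m=\prod_{e\in m}M_e$. Indeed, on $\Lambda_m\cap\Omega_{N'}$ only subsets of $m$ contribute to the sum, and outside $\Omega_{N'}$ both functions vanish.

Now let $\Psi=J_{u_*}\theta$ be as in Lemma~\ref{lem:core}. For a matching $l$ put $\theta_l=T_l\theta$, where $T_l=\prod_{e\in l}T_e$. We regard $\theta_l$ as a function of the $N-2|l|$ particles outside $l$, with values in $\bigotimes_{e\in l}(\mathcal{H}_*\otimes L^2(\R^3))$. Its components in an orthonormal basis of this space are functions of the type $\phi$. Summing over these components and using $N<N_f$ we get $\cE(\mathcal{M}\theta_l)\geq0$. By Lemma~\ref{lem:gs} it is enough to prove
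\begin{equation}\label{dil}
\sum_l\cE(\mathcal{M}\theta_l)\leq\cE_{u_*}(\theta).
\end{equation}

Split each term on the lhs according to the matching $m'$ of the particles outside $l$, and collect the terms with a given $m=l\cup m'$. They involve the functions $M_{m\setminus l}T_l\theta$, $l\subset m$, integrated over the same set $Z_m$. There are two kinds of contributions.

The derivatives in the variables of $Z_m$ commute with $M_e$ and $T_e$. We add the missing non--negative terms with derivatives in the centres of the pairs in $l$. Then, by the isometry, the sum over $l\subset m$ equals the corresponding term of $\cE_{u_*}(\theta)$ on $\Lambda_m$.

The derivative in $r_e$ and the potential $Y(r_e)$, for $e\in m$, occur only when $e\notin l$. Summing over $l\subset m\setminus\{e\}$ and using the isometry for the other pairs we obtain the lhs of (\ref{onepair}) for the pair $e$. The rhs of (\ref{onepair}) is the corresponding term of $\cE_{u_*}(\theta)$ on $\Lambda_m$. Summation over $m$ proves (\ref{dil}).
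\end{proof}

The upper bound on $N_f$ comes from a trial state of Bogoliubov type, namely a condensate dressed with singlet pairs.

\begin{lemma}\label{lem:bog}
Let R1, R2 hold. There is a constant $C$, which depends on $V$ but not on $f$ or $U$, such that $H_N$ has negative spectrum for some $N\leq Cn$.
\end{lemma}
\begin{proof}
Choose a real $\varphi\in C_0^\infty(\R^3)$ and a real symmetric $\kappa\in C_0^\infty(\R^6)$ with
\begin{equation}\label{neg}
\|\nabla\varphi\|^2-8\pi\int\kappa(x,x)\varphi(x)^2d^3x\leq-1 .
\end{equation}
Let $k$ be the operator with kernel $\kappa(x,y)u_\eps(x-y)$. Cutting $\kappa$ off near the diagonal we achieve $\|k\|_{HS}\leq1/4$ for all $\eps$. By (\ref{sc1}) and Young's inequality $k$ is bounded from $L^2$ to $H^1\cap L^\infty$ uniformly in $\eps$, and all functions in its range are supported in a fixed ball.

Let $g=\sqrt{\mu n}\,(1-k)\varphi$, where $\mu\geq1$ is fixed below. In the bosonic Fock space over $L^2(\R^3;\mathbb{C}^n)$ consider
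\begin{eqnarray*}
\fl\sum_Nt^N\Psi^{(N)}=\exp\Bigl(t\int g(x)a_1^*(x)d^3x\\
+\frac{t^2}2\sum_{b=1}^n\int k(x,y)a_b^*(x)a_b^*(y)d^3x\,d^3y\Bigr)|0\rangle .
\end{eqnarray*}
For real $t$ with $|t|<2$ this is a Gaussian state with the squared norm
\[
Z(t)=\det(1-t^4k^2)^{-n/2}\exp\bigl[t^2\bigl(g,(1-t^2k)^{-1}g\bigr)\bigr].
\]
Its mean field is $\varphi_tv_1$, and its truncated two--point functions in each spin component are $\alpha_t$ (anomalous) and $\gamma_t$ (normal), where
\[
\varphi_t=\frac t{1-t^2k}\,g,\qquad\alpha_t=\frac{t^2k}{1-t^4k^2},\qquad\gamma_t=\frac{t^4k^2}{1-t^4k^2}.
\]
Put $E_N=(\Psi^{(N)},H_N^\eps\Psi^{(N)})$. By Wick's theorem $\sum_Nt^{2N}E_N=Z(t)E(t)$ with
\begin{eqnarray}
\fl E(t)=\int(\nabla\varphi_t)^2+\int V_\eps(x-y)\alpha_t(x,y)\varphi_t(x)\varphi_t(y)\nonumber\\
+n\Bigl[\mathrm{Tr}(-\Delta\gamma_t)+\frac12\int V_\eps(x-y)\alpha_t(x,y)^2\Bigr]+R(t).\label{wick}
\end{eqnarray}
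Here $R(t)$ is a sum of integrals of $V_\eps$ or $U_\eps$ against products of $\gamma_t$ and $\varphi_t$. These functions are bounded and compactly supported, so $R(t)=\mathcal{O}(\eps)$ by (\ref{sc2}). All these expressions are analytic for complex $|t|<2$, and our estimates are uniform for $|t|\leq\sqrt2$.

We claim that the square bracket in (\ref{wick}) is bounded by a constant $C_1$ independent of $n$, $\mu$ and $\eps\leq1$. Write $\alpha_t=t^2k+kB_1k$ and $\gamma_t=t^4k^2+k^2B_2k^2$ with bounded $B_1,B_2$. Since $V_\eps u_\eps=2\Delta u_\eps$, the leading terms give
\[
\frac{t^4}2\int\bigl(|\nabla k|^2+V_\eps k^2\bigr)d^3x\,d^3y=\frac{t^4}2\int u_\eps^2|\nabla\kappa|^2d^3x\,d^3y ,
\]
which is bounded. Further, $|\mathrm{Tr}(-\Delta k^2B_2k^2)|\leq\|B_2\|\|k\|_{L^2\to H^1}^2\|k\|_{HS}^2$. Finally, the kernel of $kB_1k$ is bounded and compactly supported, while $V_\eps$ and $V_\eps u_\eps$ are bounded in $L^1$. This proves the claim.

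We have $\varphi_1=\sqrt{\mu n}\,\varphi$. So by (\ref{sc2}) and (\ref{neg}) $E(1)\leq(C_1-\mu)n+o(1)$ as $\eps\to0$. We fix $\mu=C_1+2$ and then take $\eps$ small, depending on $n$ and $U$. The norm of $\varphi_t$ in $H^1\cap L^\infty$ is at most $C\sqrt n$. Therefore
\[
Z(1)E(1)\leq-n,\qquad|Z(t)E(t)|\leq e^{C_2n}\quad(|t|\leq\sqrt2),
\]
where $C_2$ depends only on $V$. Cauchy's estimate gives $|E_N|\leq2^{-N}e^{C_2n}$. Hence $\sum_{N\leq Cn}E_N<0$ for a suitable $C$, and one of these $E_N$ is negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:4}]
The lower bound in (\ref{nf}) is Theorem~\ref{th:2}. Let $N_0<N_f$ be finite. By Lemmas~\ref{lem:core} and \ref{lem:dom} there is a radial $U\in C_0^\infty$, $U\geq0$, such that for $V=V_*$ all $H_N$ with $2\leq N\leq N_0$ have the properties listed in (b). (For $N=2$ see the proof of Theorem~\ref{th:3}.) Lemma~\ref{lem:bog} for $V_*$ shows that $N_0<Cn$, which gives the upper bound in (\ref{nf}). For $f=1$ Theorem~\ref{th:1} shows that $N_0<4$, so $N_1=4$.

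To prove (a) take $\theta\in\cD_{N_f}$ with $\cE(\theta)<0$ and put $\Psi_\eps=J_{u_\eps}\theta$. On the support of $\theta$ the variable $\rho$ is bounded above and away from zero. The function $(1-P_e)\Psi_\eps$ does not contain the factor $u_\eps(r_e)$, so the terms with $U_\eps$ are $\mathcal{O}(\eps)$ by (\ref{sc1}), (\ref{sc2}). By Lemma~\ref{lem:gs}
\[
(\Psi_\eps,H_{N_f}^\eps\Psi_\eps)=\cE_{u_\eps}(\theta)+\mathcal{O}(\eps)\to\cE(\theta)<0,
\]
and Lemma~\ref{lem:shell} applies. Part (b) follows from (a), the choice $N_0=N_f-1$ and the HVZ theorem.
\end{proof}

\section{Spinless Bosons and Physical Applications}\label{sec:6}

For $f=0$ one has $P_{ij}=1$ in (\ref{ham}), and attractive forces produce no such effect. We now drop R1, R2.

\begin{theorem}\label{th:5}
Let $f=0$ and $N\geq4$. Let $V$ be even, with $-C(1+|r|)^{-3-\delta}\leq V(r)\leq0$ for some $\delta>0$. If $\sigma_{ess}(H_N)=[0,\infty)$, then $H_N$ has finitely many negative eigenvalues.
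\end{theorem}
\begin{proof}
By the HVZ theorem $H_k\geq0$ for $k<N$. This remains true without the symmetry restriction, which does not change the bottom of the spectrum. We use the following theorem from Sec.~III of \cite{g2}. Let $N\geq4$, let the pair potentials belong to $L^1\cap L^3$ and let $\sigma_{ess}(H_N)=[0,\infty)$. If no pair is at critical coupling and no subsystem of $N-2$ or fewer particles has a square integrable zero energy ground state, then the number of negative eigenvalues is finite.

The pairs are not at critical coupling, for otherwise $H_3$ would have negative spectrum by the three--body Efimov effect \cite{yafaev,sobolev}. Suppose that $H_k\psi=0$ with $0<\psi\in L^2$ and $2\leq k\leq N-2$. We regard functions on $X_k$ as translation invariant functions on $\R^{3k}$ and integrate modulo translations. We use a device familiar from probability theory and add a conditionally independent copy of the last particle. With $x=(x_1,\ldots,x_{k-1})$ put
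\begin{eqnarray*}
\phi(x)^2=\int\psi(x,y)^2d^3y,\qquad g=\psi/\phi,\\
\Psi(x,y,y')=\phi(x)g(x,y)g(x,y').
\end{eqnarray*}
The maps $v\mapsto\|v\|$ and $v\mapsto v\otimes v/\|v\|$ are Lipschitz on $L^2(\R^3)$, so $\phi,\Psi\in H^1$. Since $\int g^2d^3y=1$, we have $\int g\nabla_xg\,d^3y=0$. All mixed terms in the kinetic energies therefore vanish, and
\[
\|\nabla\psi\|^2=\|\nabla\phi\|^2+\|\phi\nabla g\|^2,\qquad\|\nabla\Psi\|^2=\|\nabla\phi\|^2+2\|\phi\nabla g\|^2 .
\]
Adding the potential energies we obtain
\[
(\Psi,H_{k+1}\Psi)=2(\psi,H_k\psi)-(\phi,H_{k-1}\phi)+\bigl(\Psi,V(y-y')\Psi\bigr).
\]
The first term is zero and the second is non--positive. The third is negative, because $\Psi>0$ and $V$ does not vanish identically. This contradicts $H_{k+1}\geq0$.
\end{proof}

The interaction (\ref{ham}) with $f=1$ describes a spinor Bose gas with degenerate Zeeman levels. At low energies such a gas has two scattering lengths, $a_0$ and $a_2$, and R2 corresponds to $|a_0|=\infty$. The three--body problem for these gases was analysed in \cite{colussi}. Theorem~\ref{th:3} suggests looking, in the regime $|a_0|\gg|a_2|$, for a series of very large tetramers which is not accompanied by any series of trimers. This would distinguish them from the known tetramers of spinless bosons, which are attached to Efimov trimers \cite{bazak}. Unlike the fermionic effect of \cite{castin}, no special mass ratio is needed. In real atoms, which form deeply bound molecules, one would expect such states to appear as loss resonances.

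We have proved only a logarithmic lower bound on the number of levels. It is natural to expect that they form an asymptotically geometric sequence with a universal ratio. The value of this ratio, and the exact values of $N_f$ for $f\geq2$, remain to be determined.

\end{document}
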